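\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}

\title{Toric nearly parallel $G_2$ manifolds and an affine Minkowski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which actions of a $4$-torus on a closed $7$-manifold preserve a nearly parallel $G_2$ structure, by solving a sixth order Minkowski problem for convex bodies in $\R^4$. This gives Einstein metrics whose cones have holonomy $\mathrm{Spin}(7)$ on $\#_b(\Sp^2\times\Sp^5)\,\#_{3b+5}(\Sp^3\times\Sp^4)$ for every $b\geq0$. We also show that polynomial solutions of the toric nearly K\"ahler equation are cubic.
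\end{abstract}

\section{Introduction}

A $G_2$ structure $\varphi$ on a $7$-manifold is \emph{nearly parallel} if $d\varphi=4\psi$, where $\psi=*\varphi$. Its metric then satisfies $\Ric=6g$, and the metric cone has holonomy in $\mathrm{Spin}(7)$ \cite{Bar}. The structure is \emph{proper} if the cone over the universal cover has holonomy equal to $\mathrm{Spin}(7)$. These manifolds and nearly K\"ahler $6$-manifolds provide the links of all cones with exceptional holonomy.

Closed proper examples are hard to find. The literature contains the homogeneous ones \cite{FKMS}, the squashed $3$-Sasakian manifolds \cite{FKMS,GS,BGMR}, and a recent cohomogeneity one structure on the Berger space \cite{SS}. All of them have $b_3=0$ and an automorphism group of rank at most three.

In both dimensions it is natural to impose the largest possible torus symmetry. For nearly K\"ahler manifolds this is a $3$-torus. Moroianu and Nagy \cite{MN} reduced the local theory to one scalar equation. Dixon \cite{Dix} proved that in the complete case the multi-moment maps identify the orbit space with $\Sp^3$, and that at least four orbits are singular. In dimension seven the maximal rank is four. We call a connected nearly parallel $G_2$ manifold \emph{toric} if $\varphi$ is invariant under an effective action of $\T=\R^4/2\pi\Z^4$. Its cone is then toric in the sense of Madsen and Swann \cite{MS}. Russo and Swann \cite{RS} found local examples and pointed out that no complete one was known.

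Our main result decides which torus actions occur. A \emph{weight system} is a finite set of distinct primitive vectors $v_1,\dots,v_k\in\Z^4$ which span $\R^4$ and have sum zero. In particular $k\geq5$. The multi-moment map $\mu:M\to\R^4$ is defined by $\varphi(X,Y,Z)=\det(\mu,X,Y,Z)$, where we identify $X,Y,Z\in\R^4$ with the vector fields they generate.

\begin{theorem}\label{thmMain}
\begin{enumerate}
\item[(a)] Let $M$ be a closed toric nearly parallel $G_2$ manifold. Then $\mu/|\mu|$ induces a homeomorphism $M/\T\to\Sp^3$. Only finitely many orbits are not free. Each has as stabiliser a circle generated by a primitive vector $v_i$ in the direction of $\mu$. The $v_i$ form a weight system, which determines $M$ up to equivariant diffeomorphism. The structure is proper.
\item[(b)] Every weight system arises from a closed toric nearly parallel $G_2$ manifold $M$. It can be chosen so that
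$$C^{-1}\leq\Vol(M)\sum_{i<j<l<m}|\det(v_i,v_j,v_l,v_m)|\leq C,$$
where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

Thus a finite set of rational rays in $\R^4$ is the image of the singular orbits of a toric $\mathrm{Spin}(7)$ cone with closed smooth link exactly when its primitive generators form a weight system. Working out the topology gives the following.

\begin{cor}\label{corTop}
For every $b\geq0$, the manifold
$$N_b=\#_b(\Sp^2\times\Sp^5)\,\#_{3b+5}(\Sp^3\times\Sp^4)$$
has a proper toric nearly parallel $G_2$ structure. For $b\geq1$ it has a sequence of them with volumes tending to zero. The only closed simply connected toric nearly parallel $G_2$ manifold with $b_2=0$ is, up to diffeomorphism, $N_0=\#_5(\Sp^3\times\Sp^4)$.
\end{cor}

The proof rests on a link with affine differential geometry. We show that $\mu$ is the affine conormal map of a convex hypersurface in $\R^4$. The equation $d\varphi=4\psi$ becomes the Euler--Lagrange equation of the total affine mean curvature, and the singular orbits appear in it as point masses. We solve this equation by degree theory. Although it has order six, the key a priori estimate follows from three applications of the maximum principle. In dimension four, positive Einstein metrics with torus symmetry have recently been constructed by Li and Sun \cite{LS}; we do not use their results. We do not prove that the weight system determines $\varphi$, and leave this open.

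The last section returns to dimension six. The toric nearly K\"ahler equation of \cite{MN} for a function $\phi$ on $\R^3$ is
\begin{equation}\label{eqNK}
\det\Hess\phi=\left(\tfrac83-\tfrac{11}3\partial_r+\partial_r^2\right)\phi,\tag{$\star$}
\end{equation}
where $\partial_r$ is the Euler vector field. Dixon \cite{Dix} classified its polynomial solutions up to degree five and expected that there are no others. We confirm this.

\begin{theorem}\label{thmPoly}
Let $\phi$ be a polynomial solution of \eqref{eqNK} whose Hessian at the origin is positive definite. Up to a linear change of coordinates and the addition of a linear function, $\phi=3+x^2+y^2+z^2+xyz/\sqrt3$, the potential of the homogeneous $\Sp^3\times\Sp^3$.
\end{theorem}

\section{Local theory}\label{secLoc}

Indices $a,b,c,\dots$ run over $1,2,3$ and are summed when repeated. We omit wedge signs, and write $\eta^{\hat1}=\eta^{23}$, $\eta^{\hat2}=\eta^{31}$, $\eta^{\hat3}=\eta^{12}$ for any triple of $1$-forms. We identify $\R^4$ with its dual.

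We begin with the geometry of the orbit space. Let $(B,\gamma)$ be an oriented Riemannian $3$-manifold, with local oriented orthonormal coframe $\eta^a$ and volume form $dA$. The symbols $\nabla$, $*$ and $\Delta=\tr\nabla^2$ refer to $\gamma$. Suppose that $\mu:B\to\R^4$ satisfies
\begin{equation}\label{eqFrame}
d\mu=\mu_a\eta^a,\qquad\det(\mu,\mu_1,\mu_2,\mu_3)=1.
\end{equation}
Let $(\xi,\xi^1,\xi^2,\xi^3)$ be the basis dual to $(\mu,\mu_1,\mu_2,\mu_3)$. Define $\omega_{ab}$ and $S_{ab}$ by the first of the following equations; the other two follow by duality.
\begin{equation}\label{eqStr}
d\mu_a=\mu_b\omega_{ba}-\mu S_{ab}\eta^b,\qquad d\xi=S_{ab}\xi^a\eta^b,\qquad d\xi^a=-\omega_{ab}\xi^b-\xi\eta^a.
\end{equation}
Differentiating \eqref{eqFrame} shows that $d\eta^a=-\omega_{ab}\eta^b$, that $\omega_{aa}=0$, and that $S$ is symmetric. Put $s=\tr S$, and let $S_0$ be the trace-free part of $S$.

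\begin{defn}
The pair $(\gamma,\mu)$ is a \emph{conormal structure} if \eqref{eqFrame} holds and $\xi^a\eta^a$ is closed. We then write $\xi^a\eta^a=dy$ locally, and set
\begin{align}
\cE&=\tfrac32s^2-\tfrac52|S|^2-\Delta s=\tfrac23s^2-\tfrac52|S_0|^2-\Delta s,\label{eqE}\\
F&=\tfrac1{10}\,\mu*ds+\mu_a\left(\tfrac3{20}s\delta_{ab}-\tfrac14S_{ab}\right)\eta^{\hat b}.\label{eqF}
\end{align}
\end{defn}

Since $d(\xi^a\eta^a)=-\xi^a(\omega_{ab}+\omega_{ba})\eta^b$, closedness means that the symmetric part of $\omega_{ab}$ is $A_{abc}\eta^c$ for a totally symmetric tensor $A$. This tensor is trace-free, and the skew part of $\omega$ is the Levi-Civita connection.

\begin{lemma}\label{lemIds}
A conormal structure satisfies
\begin{gather*}
\Delta\mu=-s\mu,\qquad\nabla^2_{ab}y=-\delta_{ab}\xi-A_{abc}\xi^c,\qquad\nabla_bS_{ab}=\nabla_as-A_{abc}S_{bc},\\
\Ric_{ab}=\tfrac12(S_{ab}+s\delta_{ab})+A_{acd}A_{bcd},\qquad dF=-\tfrac1{10}\cE\mu\,dA.
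\end{gather*}
\end{lemma}
\begin{proof}
The first two identities are read off from \eqref{eqStr}. The equation $d^2\xi=0$ says that $\nabla_dS_{cb}-A_{acd}S_{ab}$ is symmetric in $b$ and $d$, and the trace over $c=d$ is the third. The equation $d^2\mu_b=0$ gives $d\omega_{ab}+\omega_{ac}\omega_{cb}=S_{bc}\eta^a\eta^c$. Taking the skew part, the curvature of $\gamma$ is
$$\tfrac12(S_{bc}\eta^a-S_{ac}\eta^b)\eta^c-A_{acd}A_{bce}\eta^d\eta^e,$$
which contracts to the fourth. Finally, if $F=\mu F^0+\mu_aF^a$, then
$$dF=\mu(dF^0-S_{ab}\eta^bF^a)+\mu_a(\eta^aF^0+dF^a+\omega_{ab}F^b).$$
The first bracket is $-\frac1{10}\cE\,dA$. By the third identity, the second bracket is $(\frac1{10}+\frac3{20}-\frac14)\nabla_as\,dA=0$.
\end{proof}

Our convention for $G_2$ structures is that, in an adapted orthonormal coframe,
\begin{equation}\label{eqModel}
\varphi=\theta^{123}-\theta^a(e^0e^a+e^{\hat a}),\qquad\psi=e^{0123}-\theta^{\hat a}(e^0e^a+e^{\hat a}).
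\end{equation}

\begin{theorem}\label{thmLocal}
Let $(\gamma,\mu)$ be a conormal structure on $B$ with $s>0$, and let $\theta=\mu\theta^0+\mu_a\theta^a$ be a connection with curvature $F$ on a principal $\T$-bundle over $B$. Then \eqref{eqModel}, with
\begin{equation}\label{eqCoframe}
e^0=-\tfrac14H^{-1/2}\theta^0,\qquad e^a=H^{1/2}\eta^a
\end{equation}
and $H=s/40$, is a toric nearly parallel $G_2$ structure with multi-moment map $\mu$. Conversely, on a toric nearly parallel $G_2$ manifold all finite stabilisers are trivial, and the structure has this form where the action is free.
\end{theorem}
\begin{proof}
We start with the converse. An invariant form restricts to a closed form on each orbit, so $\psi=\frac14d\varphi$ vanishes on the orbits. At a point with finite stabiliser, $\varphi$ therefore vanishes on the $3$-plane normal to the orbit. The group $G_2$ acts simply transitively on orthonormal triples on which $\varphi$ vanishes. So each orthonormal horizontal coframe $e^a$ extends uniquely to a coframe satisfying \eqref{eqModel}. The stabiliser fixes the vertical vectors and $\varphi$, hence the whole coframe, and so it is trivial.

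The restriction of $\varphi$ to the orbit is $\theta^{123}$, so $\mu$ generates a non-zero multiple of the vector dual to $e^0$. Changing the signs of $e^0$ and all the $e^a$ preserves \eqref{eqModel}, and we orient the orbit space by requiring $e^0(\mu)<0$. Define $H>0$ by $e^0(\mu)=-\frac14H^{-1/2}$, and define $\theta^0,\eta^a$ by \eqref{eqCoframe}. The metric connection on the torus bundle is then $\theta=\mu\theta^0+\mu_a\theta^a$ for vectors $\mu_a$ with $\det(\mu,\mu_1,\mu_2,\mu_3)=1$, and
$$\varphi=\theta^{123}-\tfrac14\theta^0\theta^a\eta^a-H\theta^a\eta^{\hat a},\qquad 4\psi=\theta^0\eta^a\theta^{\hat a}-4H\theta^{\hat a}\eta^{\hat a}-H\theta^0\eta^{123}.$$

For both directions it remains to decide when such a form satisfies $d\varphi=4\psi$. As $\theta^{123}$ is the $3$-form $\det(\mu,\cdot,\cdot,\cdot)$ applied to $\theta$, the terms with three vertical factors agree exactly when $d\mu=\mu_a\eta^a$. Assume this, and write $d\theta=\mu F^0+\mu_aF^a$. By \eqref{eqStr},
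$$d\theta^0=F^0+S_{ab}\eta^b\theta^a,\qquad d\theta^a=F^a+\theta^0\eta^a-\omega_{ab}\theta^b,$$
and therefore
\begin{align*}
d\varphi-4\psi={}&\theta^{\hat a}\left(F^a+4H\eta^{\hat a}-\tfrac14(s\delta_{ab}-S_{ab})\eta^{\hat b}\right)+\tfrac14\theta^0\theta^a(\omega_{ab}+\omega_{ba})\eta^b\\
&+\theta^0\left(\tfrac14F^a\eta^a-2H\eta^{123}\right)+\theta^a\left(dH\,\eta^{\hat a}-\tfrac14F^0\eta^a\right).
\end{align*}
The four terms must vanish separately. The second says that $(\gamma,\mu)$ is a conormal structure. The first and third give $H=s/40$ and determine $F^a$. The fourth gives $F^0=4*dH$. These values of $F^a$ and $F^0$ are those in \eqref{eqF}.
\end{proof}

By lemma \ref{lemIds}, the connection exists locally exactly when $\cE=0$. This scalar equation is the counterpart of \eqref{eqNK} in dimension seven.

\section{Relation to affine geometry}\label{secAff}

Let $x$ denote a point of the unit sphere $\Sp^3\subset\R^4$, and $dx$ the round volume form. We extend each function $\phi$ on $\Sp^3$ to be homogeneous of degree one. We write $D\phi$ for its Euclidean gradient, and $W_\phi$ for the restriction of $D^2\phi$ to $T\Sp^3$.

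A smooth function $h$ with $W_h>0$ is the support function of a convex body $K$, whose boundary is parametrised by $y=Dh$. Set
$$f=\det W_h,\qquad\rho=f^{-1/5},\qquad\mu=x/\rho,\qquad\gamma=\rho^{-1}W_h.$$
Then $dA=\rho^{-4}dx$, which gives \eqref{eqFrame}. Also $\langle dy,\mu\rangle=0$ and $\langle dy,d\mu\rangle=\gamma$, so $dy=\xi^a\eta^a$. Thus $(\gamma,\mu)$ is a conormal structure, with
$$\xi=D\rho,\qquad S=W_h^{-1}W_\rho.$$
In classical language \cite{LSZ}, $\gamma$ is the Blaschke metric of $\partial K$, $\mu$ is its conormal, $S$ is its affine shape operator, and $s/3$ is its affine mean curvature. The metric $\gamma$ and the functions $s$ and $\cE$ are invariant under volume preserving affine maps of $K$. Dilating $K$ by $\ell$ multiplies $\gamma$ by $\ell^{8/5}$ and $s$ by $\ell^{-8/5}$.

Since $\phi/\rho=\phi\circ\mu$ and $\Delta\mu=-s\mu$, the chain rule gives
\begin{equation}\label{eqLap}
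\Delta(\phi/\rho)=\tr(W_h^{-1}W_\phi)-s\phi/\rho.
\end{equation}
Taking $\phi=\tau:=\rho s$, and writing $\sigma_2$ for the second elementary symmetric function, we get
\begin{equation}\label{eqE2}
\cE=5\sigma_2(S)-\tr(W_h^{-1}W_\tau).
\end{equation}
Define
$$\cM(h)=f\cE,\qquad I(h)=\int s\,dA.$$
The last identity of lemma \ref{lemIds} becomes
\begin{equation}\label{eqdF}
dF=-\tfrac1{10}\,x\,\cM(h)\,dx.
\end{equation}

\begin{lemma}\label{lemVar}
The derivative of $I$ at $h$ in the direction $\phi$ is $\frac25\int\phi\,\cM(h)\,dx$. Consequently
$$\int x\,\cM(h)\,dx=0,\qquad\int y\otimes x\;\cM(h)\,dx=\tfrac12I(h)\Id.$$
\end{lemma}
\begin{proof}
Let $[\cdot,\cdot,\cdot]$ be the symmetric trilinear form with $[\phi,\phi,\phi]=\det W_\phi$. The mixed volume $\int\phi_0[\phi_1,\phi_2,\phi_3]\,dx$ is symmetric in all four arguments \cite{Sch}. We have $I=3\int\rho[\rho,h,h]\,dx$, and the variation of $\rho$ is $-\frac35\rho[\phi,h,h]/f$. So the variation of $I$ is
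$$\int\phi\left(6[\rho,\rho,h]-\tfrac65[\tau,h,h]\right)dx.$$
By \eqref{eqE2}, $\cM=15[\rho,\rho,h]-3[\tau,h,h]$, which proves the first claim. The two identities follow by differentiating the invariance of $I$ under translations, and the relation $I(h\circ L)=(\det L)^{1/5}I(h)$ at $L=\Id$.
\end{proof}

The classical Minkowski problem prescribes $f$, which is the first variation of the volume $|K|$ and satisfies
\begin{equation}\label{eqVol}
\int xf\,dx=0,\qquad\int y\otimes x\;f\,dx=|K|\Id.
\end{equation}
We will instead prescribe $\cM(h)$.

\section{Global properties}\label{secGlobal}

In this section $M$ is a closed toric nearly parallel $G_2$ manifold.

We will need the Gibbons--Hawking description \cite{GH} of flat space. Let $z\mapsto w$ be the Hopf map $\R^4\to\R^3$, normalised so that $r:=|w|=\frac12|z|^2$. Its standard connection $\vartheta$ has $d\vartheta=*_0d(1/2r)$, where $*_0$ is the Euclidean star. The coframe
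\begin{equation}\label{eqFlat}
e_0^0=-(2r)^{1/2}\vartheta,\qquad e_0^a=(2r)^{-1/2}dw^a
\end{equation}
is orthonormal for the flat metric, and the forms $e_0^0e_0^a+e_0^{\hat a}$ have constant coefficients on $\R^4$. The integral of $d\vartheta$ over a sphere about the origin is $-2\pi$.

\begin{lemma}\label{lemSing}
There are finitely many non-free orbits. The stabiliser of each is a circle, which acts on the normal space by the Hopf action and has a primitive generator $v_i$ that is a positive multiple of $\mu$. If $\Sigma_i\subset M/\T$ is the boundary of a small ball about this orbit, then
\begin{equation}\label{eqFlux}
\int_{\Sigma_i}F=-2\pi v_i.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma\subset G_2$ be the stabiliser of a point $p$ on a non-free orbit. It has positive dimension and fixes the tangent space of the orbit. A maximal torus of $G_2$ fixes only a line, so $\dim\Gamma=1$ and the orbit has dimension three. The fixed space of $\Gamma$ is a proper subspace closed under the cross product. Hence it equals the tangent space of the orbit, which is therefore associative. So $\Gamma$ is an abelian subgroup of $\mathrm{SU}(2)$ containing a circle, and must be that circle. By the slice theorem such orbits are isolated. The form $\varphi$ is non-zero on the orbit, so $\mu(p)$ is non-zero and spans the Lie algebra of $\Gamma$.

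The slice theorem also gives \eqref{eqFlux} up to sign. We oriented the orbit space so that $-\mu\lrcorner\psi$ is positive on horizontal spaces. On the slice, invariance gives $\mu=\mu(p)+O(|z|^2)$. So near $p$ this orientation agrees with the one defined by $\psi_p$ and the linear action of $v_i$ on $T_pM$. Now $G_2$ is transitive on associative planes, and all generators of $\mathfrak{su}(2)$ with period $2\pi$ are conjugate. The sign can therefore be computed in the model \eqref{eqFlat}, where it is negative.
\end{proof}

The next statement is the analogue of the main theorem of \cite{Dix}.

\begin{prop}\label{propSphere}
The map $\bar\mu:M/\T\to\Sp^3$ induced by $\mu/|\mu|$ is a homeomorphism, and the $v_i$ form a weight system. Moreover $\pi_1(M)\cong\Z^4/\langle v_1,\dots,v_k\rangle$, and $b_2(M)=k-5$ if this group is trivial.
\end{prop}
\begin{proof}
We have seen that $\mu$ never vanishes. By lemma \ref{lemSing}, $M/\T$ is a closed topological $3$-manifold. By \eqref{eqFrame}, $\bar\mu$ is a local diffeomorphism at free orbits. Let $Q$ be the image of the non-free orbits. Then $\bar\mu^{-1}(Q)$ is closed and countable, so its complement is connected and dense. This complement is a covering space of the simply connected set $\Sp^3\setminus Q$, and so is mapped homeomorphically onto it. The fibre over $q\in Q$ is the nested intersection of the closures of the preimages of small punctured balls about $q$. It is therefore non-empty and connected, and being countable it is a point.

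Thus $\bar\mu$ is a homeomorphism and the $v_i$ are distinct. Their sum is zero by \eqref{eqFlux} and Stokes' theorem. Removing the non-free orbits, which have codimension four, changes neither $\pi_1$ nor $\pi_2$. So there is an exact sequence
$$0\to\pi_2(M)\to\pi_2(\Sp^3\setminus Q)\to\Z^4\to\pi_1(M)\to0,$$
in which $\Sigma_i$ is sent to $\pm v_i$. By Myers' theorem $\pi_1(M)$ is finite, so the $v_i$ span. The last claim follows from $\pi_2(\Sp^3\setminus Q)\cong\Z^{k-1}$.
\end{proof}

The following is observed in \cite{RS}. We include a short proof.

\begin{lemma}\label{lemProper}
The structure on $M$ is proper.
\end{lemma}
\begin{proof}
We may assume that $M$ is simply connected. If it is not proper, its cone is $\R^8$ or has holonomy $\mathrm{SU}(4)$ or $\mathrm{Sp}(2)$ \cite{Bar}. The first case is excluded because $\mathrm{Spin}(7)$ has rank three.

An invariant parallel form on a cone has an invariant primitive, so it vanishes on the orbits. For $\mathrm{SU}(4)$, the torus fixes a vector in the plane of parallel spinors, and hence the whole plane. It then preserves the K\"ahler form and the holomorphic volume form, which cannot both vanish on a $4$-plane. For $\mathrm{Sp}(2)$, a $3$-dimensional subtorus preserves all three K\"ahler forms. But a $3$-plane isotropic for all three has a quaternionic span of real dimension $12$.
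\end{proof}

\section{A priori estimates}\label{secEst}

\begin{defn}
A smooth function $h$ on $\Sp^3$ is \emph{admissible} if $W_h>0$, $s>0$ and $\cE\geq0$.
\end{defn}

Admissibility is preserved by all affine maps of $K$. By John's theorem, such a map arranges that $1\leq h\leq4$. Our estimates use the quantities
$$R=|\nabla y|^2=\rho\sum\lambda_i,\qquad N=R+\frac{5|\xi|^2}{2s},$$
where the $\lambda_i$ are the eigenvalues of $W_h$. When $\cE=0$, the function $N$ is the sum of the squared lengths of the four standard Killing fields. This is the reason to expect a Bochner inequality.

\begin{lemma}\label{lemBochner}
If $h$ is admissible, then $\Delta N\geq-\frac4{15}sN$.
\end{lemma}
\begin{proof}
Let $u$ and $\chi$ be corresponding components of $y$ and $\xi$. Put $a=\chi/s$ and $A_u=A(\nabla u,\cdot,\cdot)$. We have $\nabla\chi=S\nabla u$ and $\nabla^2u=-\chi\gamma-A_u$. Lemma \ref{lemIds} and Bochner's formula give
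\begin{align*}
\tfrac12\Delta|\nabla u|^2&=3\chi^2+2|A_u|^2-\tfrac52S(\nabla u,\nabla u)+\tfrac12s|\nabla u|^2,\\
\Delta\chi&=\langle\nabla s,\nabla u\rangle-s\chi-2\langle S_0,A_u\rangle.
\end{align*}
Also $\frac12\Delta(\chi^2/s)=a\Delta\chi-\frac12a^2\Delta s+s|\nabla a|^2$ and $a\nabla s=S\nabla u-s\nabla a$. Substituting for $\Delta s$ from \eqref{eqE}, we obtain
\begin{align*}
\tfrac12\Delta\left(|\nabla u|^2+\frac{5\chi^2}{2s}\right)={}&2\left|A_u-\tfrac54aS_0\right|^2+\tfrac52s\left|\nabla a-\tfrac12\nabla u\right|^2+\tfrac54a^2\cE\\
&-\tfrac13\chi^2-\tfrac18s|\nabla u|^2.
\end{align*}
Summing over components gives $\Delta N\geq-\frac23|\xi|^2-\frac14sR\geq-\frac4{15}sN$.
\end{proof}

The next estimate is the heart of the paper. Note that it needs no upper bound on $\cE$. The first step uses a test function of Tso \cite{Tso}. The other two are in the spirit of the determinant estimates of Trudinger and Wang \cite{TW}.

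\begin{prop}\label{propEst}
There are absolute constants $c,C>0$ such that every admissible $h$ with $1\leq h\leq4$ satisfies $c\leq\lambda_i\leq C$ and $s\geq c$.
\end{prop}
\begin{proof}
\emph{Step 1: $\rho\leq C$.} Let $m$ be the maximum of $\rho/(h-\frac12)$. At a point where it is attained, $W_\rho\leq m(W_h-\frac12\Id)$, so $0<s\leq m(3-\frac12\sum\lambda_i^{-1})$. Hence $\rho^5=\prod\lambda_i^{-1}\leq8$ at this point, which bounds $m$.

Put $\Lambda=\max\rho^{-1}$, so that $\Lambda\geq c$. Our aim is to bound $\Lambda$ from above. The inequality of arithmetic and geometric means gives
\begin{equation}\label{eqAMGM}
R\geq3\rho^{-2/3}.
\end{equation}
Let $\Phi$ be either $1/\rho$ or $h/\rho$. Then $\Phi\xi+(\nabla_a\Phi)\xi^a$ equals $x$ or $y$ respectively. Since $|y|\leq4$,
\begin{equation}\label{eqXi}
|\xi|\leq4\rho+R^{1/2}|\nabla\log\Phi|.
\end{equation}
The function $q=\frac12|y|^2$ lies in $[0,8]$ and has $\Delta q=R-3\langle y,\xi\rangle$. So
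\begin{equation}\label{eqQ}
|\nabla q|^2\leq16R,\qquad\Delta q\geq\tfrac12R-48\rho-72|\nabla\log\Phi|^2.
\end{equation}
In each of the next two steps, $\delta>0$ is a sufficiently small absolute constant.

\emph{Step 2: $s^{-1}\leq C\Lambda^{23/60}$.} Take $\Phi=1/\rho$ and $\beta=\frac{21}{20}$. By \eqref{eqE} and \eqref{eqLap},
$$-\Delta\log s\geq-\tfrac23s+|\nabla\log s|^2,\qquad\Delta\log\Phi=\rho\sum\lambda_i^{-1}-s-|\nabla\log\Phi|^2.$$
Consider a maximum point of $-\log s+\beta\log\Phi+\delta q$. There $\nabla\log s=\beta\nabla\log\Phi+\delta\nabla q$. Since $\beta>1$, this implies
$$|\nabla\log s|^2\geq\tfrac12(\beta^2+\beta)|\nabla\log\Phi|^2-C\delta^2R.$$
We add these inequalities and \eqref{eqQ}. The coefficient of $|\nabla\log\Phi|^2$ is $\frac12(\beta^2-\beta)-72\delta>0$. As the Laplacian is non-positive at a maximum,
$$(\tfrac23+\beta)s\geq\rho\left(\sum\lambda_i^{-1}+\tfrac\delta3\sum\lambda_i-48\delta\right)\geq\tfrac\delta6R.$$
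The last step uses $\sum(\lambda_i^{-1}+\frac\delta6\lambda_i)\geq\sqrt{6\delta}\geq48\delta$. By \eqref{eqAMGM}, $\Phi^\beta/s\leq C\Lambda^{\beta-2/3}$ at this point. Since $q$ is bounded, the same holds everywhere. The claim follows because $\Phi\geq c$.

\emph{Step 3: $N\leq C\Lambda^{39/60}$.} Now take $\Phi=h/\rho$ and $\beta=\frac4{15}$. By lemma \ref{lemBochner} and \eqref{eqLap},
\begin{equation}\label{eqPhi}
\Delta\log N\geq-\beta s-|\nabla\log N|^2,\qquad\Delta\log\Phi=3/\Phi-s-|\nabla\log\Phi|^2.
\end{equation}
At a maximum point of $\log N-\beta\log\Phi+\delta q$ we have $|\nabla\log N|^2\leq2\beta^2|\nabla\log\Phi|^2+32\delta^2R$. The terms in $s$ cancel, and we are left with
$$0\geq(\beta-2\beta^2-72\delta)|\nabla\log\Phi|^2+(\tfrac12\delta-32\delta^2)R-C\rho.$$
Both coefficients are positive. So $R$ and $|\nabla\log\Phi|$ are bounded at this point, and by \eqref{eqXi} so is $\xi$. Step 2 gives $N\leq C\Lambda^{23/60}$ there. Since $c\leq\Phi\leq4\Lambda$, we get $N\leq C\Lambda^{23/60+16/60}$ everywhere.

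At the minimum of $\rho$, step 3 and \eqref{eqAMGM} give $3\Lambda^{40/60}\leq C\Lambda^{39/60}$. Hence $\Lambda\leq C$. It follows that $s\geq c$, that $\sum\lambda_i\leq\Lambda N\leq C$, and that $\prod\lambda_i=\rho^{-5}\geq c$.
\end{proof}

For further regularity we restrict the homogeneous functions $h,\rho,\tau$ to an affine tangent plane of $\Sp^3$, with coordinates $w$. Writing $(h^{ij})$ for the inverse of the Hessian of $h$ in these coordinates, we have
\begin{equation}\label{eqSystem}
\det(h_{ij})=\rho^{-5},\qquad h^{ij}\rho_{ij}=\tau/\rho,\qquad h^{ij}\tau_{ij}=5\sigma_2(h^{il}\rho_{lj})-\cE.
\end{equation}

\begin{lemma}\label{lemLp}
Let $h$ be as in proposition \ref{propEst}, and let $1<p<3$ and $0<\alpha<1$. Then
$$\|s\|_{L^p}+\|\rho\|_{W^{2,p}}+\|\rho\|_{C^\alpha}+\|h\|_{C^{2,\alpha}}\leq C(p,\alpha).$$
For every admissible $h$ we have $c|K|^{1/5}\leq I(h)\leq C|K|^{1/5}$.
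\end{lemma}
\begin{proof}
The metric $\gamma$ is now uniformly equivalent to the round one. Let $0<\nu<1$. Multiplying $\Delta s\leq\frac23s^2$ by $s^{\nu-1}$ and integrating gives
\begin{equation}\label{eqCacc}
\int|\nabla s^{\nu/2}|^2dA\leq\frac{\nu^2}{6(1-\nu)}\int s^{1+\nu}dA.
\end{equation}
Multiplying the second formula of \eqref{eqPhi} by $s^\nu$, integrating by parts and using Cauchy--Schwarz gives
$$\int s^{1+\nu}dA\leq\int|\nabla s^{\nu/2}|^2dA+C\int s^\nu dA.$$
For $\nu=\frac56$ the constant in \eqref{eqCacc} is $\frac{25}{36}<1$. So $s$ is bounded in $L^{11/6}$, and then in $L^{5/2}$ by \eqref{eqCacc} and the Sobolev inequality. Applying these two again bounds $s$ in $L^{3\nu}$ for every $\nu<1$. In particular $c\leq I(h)\leq C$, and the last claim follows by affine covariance.

Integrating $\cE\geq0$ gives $\int|S|^2dA\leq\frac35\int s^2dA$. Thus $\rho$ is bounded in $W^{2,2}\subset C^{1/2}$. The logarithm of the first equation in \eqref{eqSystem} is concave and uniformly elliptic. So the Evans--Krylov--Caffarelli estimate \cite[Theorems 6.6 and 8.1]{CC} bounds $h$ in $C^{2,\alpha_0}$ for some $\alpha_0>0$. The second equation then bounds $\rho$ in $W^{2,p}$ for all $p<3$. Hence $\rho$ is bounded in $C^\alpha$, and its gradient is bounded in every $L^{p'}$ with $p'<\infty$. Finally, $L^{p'}$ estimates for $h^{ij}(h_l)_{ij}=-5\rho_l/\rho$ bound $h$ in $W^{3,p'}$, and so in $C^{2,\alpha}$.
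\end{proof}

Call a family of admissible functions \emph{bounded} if their bodies lie in a fixed ball and contain balls of a fixed radius. The normalising affine maps then range over a compact set. So the estimates above hold uniformly on a bounded family, without normalisation.

\begin{lemma}\label{lemHigher}
The following hold uniformly for $h$ in a bounded family.
\begin{enumerate}
\item[(a)] If $\cM(h)=\sigma+af$ for a constant $a\in[0,6]$, then all derivatives of $h$ are bounded in terms of $\sigma$ and its derivatives.
\item[(b)] If $\cM(h)=0$ on the ball of radius $r\leq1$ about $x_0$, then for all $j\geq1$ and $\epsilon>0$ we have, at $x_0$,
$$|D^{j+2}h|+|D^j\rho|\leq C_{j,\epsilon}\,r^{1-j-\epsilon},\qquad|D^{j-1}\tau|\leq C_{j,\epsilon}\,r^{-j-\epsilon}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (b) we may assume $\epsilon<\frac18$. Put $\alpha=1-\epsilon$ and $p=3/(2-\alpha)\in(\frac83,3)$. Use the chart centred at $x_0$, and let $P$ be the quadratic Taylor polynomial of $h$ there. On the unit ball define
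$$\tilde h(w)=\frac{(h-P)(rw)}{r^{2+\alpha}},\qquad\tilde\rho(w)=\frac{\rho(rw)-\rho(0)}{r^\alpha},\qquad\tilde\tau(w)=r^{2-\alpha}\tau(rw).$$
By lemma \ref{lemLp}, these are bounded in $C^{2,\alpha}$, $C^\alpha\cap W^{2,p}$ and $L^p$ respectively. They satisfy
$$h^{ij}\tilde h_{lij}=-5\tilde\rho_l/\rho,\qquad h^{ij}\tilde\rho_{ij}=\tilde\tau/\rho,\qquad h^{ij}\tilde\tau_{ij}=5r^\alpha\sigma_2(h^{il}\tilde\rho_{lj}),$$
where $(h^{ij})=(P_{ij}+r^\alpha\tilde h_{ij})^{-1}$ and $\rho=\rho(0)+r^\alpha\tilde\rho$.

We apply interior linear estimates \cite{GT} on successively smaller balls. The third equation bounds $\tilde\tau$ in $W^{2,p/2}\subset L^{12}$. The second then bounds $\tilde\rho$ in $W^{2,12}$, and the third bounds $\tilde\tau$ in $W^{2,6}\subset C^1$. From here Schauder estimates for the three equations in turn bound all derivatives. Scaling back gives (b).

The same argument with $r=1$ proves (a). The only change is the term $\cE$ in the third equation, which is a smooth function of $w$ and $\rho$ with controlled derivatives.
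\end{proof}

\section{Smooth solutions}\label{secSmooth}

In this section we solve the Minkowski problem with smooth data.

\begin{theorem}\label{thmMink}
Let $\sigma\geq0$ be a smooth function on $\Sp^3$, not identically zero, with $\int x\sigma\,dx=0$. Then there is an admissible $h$ with $\cM(h)=\sigma$ and $\int xh\,dx=0$.
\end{theorem}

We will deform through equations of the form
\begin{equation}\label{eqPath}
\cM(h)=t\sigma+6(1-t)f,\qquad\int xh\,dx=0,\qquad0<t\leq1.
\end{equation}
The shape of a solution is controlled by the norm $Z_\sigma(\zeta)=\int|\langle x,\zeta\rangle|\sigma\,dx$ on $\R^4$. We write $\approx$ for equality up to bounded positive factors.

\begin{lemma}\label{lemBounded}
The admissible solutions of \eqref{eqPath} with $C_0^{-1}|\zeta|\leq Z_\sigma(\zeta)\leq C_0|\zeta|$ form a bounded family, for each $C_0$.
\end{lemma}
\begin{proof}
By lemma \ref{lemVar} and \eqref{eqVol}, $\int y\otimes x\;\sigma\,dx=m\Id$ for some number $m$. Let the John ellipsoid of $K$ be $\{\|y-y_0\|\leq1\}$, so that $\|y-y_0\|\leq4$ on $K$. For each $\zeta$ we have
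$$m\zeta=\int(y-y_0)\langle x,\zeta\rangle\sigma\,dx,\qquad|\langle x,\zeta\rangle|\leq\|\zeta\|\,\langle y-y_0,x\rangle.$$
It follows that $m>0$ and
\begin{equation}\label{eqZon}
\tfrac14m\|\zeta\|\leq Z_\sigma(\zeta)\leq4m\|\zeta\|.
\end{equation}
So all axes of the ellipsoid are $\approx m$. Integrating \eqref{eqPath} against $h$ gives $2I=4tm+24(1-t)|K|$. By lemma \ref{lemLp}, this says that $m^{4/5}\approx tm+(1-t)m^4$. Hence $m\approx1$. Finally, $\int xh\,dx=0$ places the Steiner point of $K$ at the origin, so $0\in K$.
\end{proof}

When $\sigma=6$, the function $h=1$ solves \eqref{eqPath} for all $t$. Let $\phi$ belong to the space $\mathcal H_j$ of spherical harmonics of degree $j$, and put $\lambda=j(j+2)$. At $h=1$, the variations in the direction $\phi$ are
$$\dot f=(3-\lambda)\phi,\qquad\dot s=-\tfrac15(\lambda-3)(\lambda-8)\phi,\qquad\dot\cE=(\lambda+4)\dot s.$$
So the linearisation of $\cM(h)-6(1-t)f$ acts on $\mathcal H_j$ as multiplication by
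\begin{equation}\label{eqLin}
-\tfrac15(\lambda-3)\big((\lambda+4)(\lambda-8)+30t\big).
\end{equation}
Its kernel is $\mathcal H_1$ for $0<t\leq1$, and $\mathcal H_1\oplus\mathcal H_2$ for $t=0$.

\begin{lemma}\label{lemStart}
If $\sigma=6$ and $t$ is small, then $h=1$ is the only admissible solution of \eqref{eqPath}.
\end{lemma}
\begin{proof}
For a solution, $\int y\otimes x\,dx$ is a multiple of the identity. If $L$ is a trace-free symmetric matrix, the divergence theorem on the unit ball gives $5\int h\langle Lx,x\rangle dx=\int\langle y,Lx\rangle dx=0$. So every solution is orthogonal to $\mathcal H_1\oplus\mathcal H_2$.

Take solutions with $t\to0$. By lemmas \ref{lemBounded} and \ref{lemHigher}, a subsequence converges smoothly to an admissible $h$ with $\cE=6$. Evaluating \eqref{eqE} at the minimum of $s$ shows that $s\geq3$. The function $\Phi=h/\rho$ is non-negative. Lemma \ref{lemVar} and the equation $\Delta\Phi=3-s\Phi$ give
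$$\int s\,dA=3\int\Phi\,dA\leq\int s\Phi\,dA=3\int dA.$$
So $s=3$, and then $S_0=0$ by \eqref{eqE}. Thus $\partial K$ is a closed convex affine sphere, and by the Blaschke--Deicke theorem \cite{LSZ} it is an ellipsoid. After a rotation, $h=(\sum a_i^2x_i^2)^{1/2}$ with $a_i>0$. If $a_i>a_j$, exchanging $x_i$ and $x_j$ shows that $\int h(x_i^2-x_j^2)\,dx>0$, which contradicts $h\perp\mathcal H_2$. So $K$ is a ball, and $s=3$ gives $h=1$.

All solutions with small $t$ are therefore close to $1$. Project the equation to the orthogonal complement of $\mathcal H_1\oplus\mathcal H_2$. On that space its linearisation at $(h,t)=(1,0)$ is invertible, by \eqref{eqLin}. The uniqueness part of the implicit function theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmMink}]
We use Smale's degree modulo two \cite{Sm}. Suppose that $G_t$ is a smooth family of Fredholm maps of index zero on an open subset of a Banach space, with $t$ in a compact interval, and that $\{(h,t):G_t(h)=0\}$ is compact. Then the degree of $G_t$ at $0$ is defined and independent of $t$. It counts the zeros modulo two when they are non-degenerate.

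Let $X\subset C^{6,\alpha}(\Sp^3)$ and $Y\subset C^\alpha(\Sp^3)$ be the subspaces orthogonal to $\mathcal H_1$. Let $U\subset X$ be the open set where $W_h>0$ and $s>0$. By lemma \ref{lemVar} and \eqref{eqVol}, the map
$$h\mapsto\cM(h)-t\sigma-6(1-t)f$$
sends $U$ to $Y$. Its linearisation is a scalar elliptic operator whose principal part is a positive multiple of $(h^{ij}\partial_i\partial_j)^3$. So it is Fredholm of index zero. Its zeros are smooth by elliptic regularity, and they are admissible.

Start with right hand side $6$ in place of $\sigma$, and with a small $t>0$. By lemma \ref{lemStart} and \eqref{eqLin} the degree is one. Increase $t$ to $1$, and then move the right hand side linearly from $6$ to $\sigma$. Along this path the zeros form a compact subset of $U$, by lemma \ref{lemBounded}, proposition \ref{propEst} and lemma \ref{lemHigher}(a). So the degree is still one at the end, and there is a solution.
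\end{proof}

\section{Singular solutions}\label{secSing}

Fix a weight system, and put $p_i=v_i/|v_i|$ and $B=\Sp^3\setminus\{p_1,\dots,p_k\}$. For large $n$, choose smooth functions $\sigma_{n,i}\geq0$, supported within distance $1/n$ of $p_i$ and rotationally symmetric about it, with $\int x\sigma_{n,i}\,dx=20\pi v_i$. Since $\sum v_i=0$, theorem \ref{thmMink} gives a solution $h_n$ for $\sigma_n=\sum_i\sigma_{n,i}$. We have
\begin{equation}\label{eqZlim}
Z_{\sigma_n}(\zeta)\to20\pi\sum|\langle v_i,\zeta\rangle|.
\end{equation}
The limit is a norm because the $v_i$ span. So the $h_n$ form a bounded family.

By section \ref{secEst}, a subsequence converges in $C^{2,\alpha}(\Sp^3)$ for every $\alpha<1$, and smoothly on compact subsets of $B$. The limit $h$ has $W_h>0$ everywhere, and $s>0$ and $\cE=0$ on $B$. Applying \eqref{eqdF} to $h_n$ shows that the closed form $F$ of the limit satisfies \eqref{eqFlux}. Its periods thus lie in $2\pi\Z^4$, and it is the curvature of a connection $\theta$ on a principal $\T$-bundle $\mathring M\to B$. Theorem \ref{thmLocal} gives a nearly parallel $G_2$ structure $\varphi$ on $\mathring M$. It remains to add the singular orbits.

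Fix $p=p_i$ and $v=v_i$. Take oriented linear coordinates $w$ on the affine chart centred at $p$ such that $\gamma(p)=|dw|^2$, and put $r=|w|$. We write $O_*(r^m)$ for a quantity whose $j$th derivatives are $O(r^{m-j-\epsilon})$ for all $j\geq0$ and $\epsilon>0$. Obtain $\eta^a$ from $dw^a$ by the Gram--Schmidt process. Lemmas \ref{lemLp} and \ref{lemHigher}(b) give
\begin{equation}\label{eqAsy}
\begin{gathered}
\eta^a=dw^a+O_*(r),\qquad\mu=\mu(p)+O_*(r),\qquad\xi^a=\xi^a(p)+O_*(r),\\
\mu_a,\ \xi=O_*(1),\qquad S,\ \tau=O_*(r^{-1}).
\end{gathered}
\end{equation}
The vectors $\xi^a(p)=\partial y/\partial w^a$ form a basis of $v^\perp$.

\begin{lemma}\label{lemPole}
We have $s=\kappa/r+O_*(1)$, where $\kappa\mu(p)=5v$. Moreover $F=v\,d\vartheta+d\beta$ for an $\R^4$-valued $1$-form $\beta=O_*(1)$ on the punctured ball.
\end{lemma}
\begin{proof}
The matrix $h^{ij}$ is a constant multiple of $\delta^{ij}$ up to $O_*(r)$. By \eqref{eqSystem}, the Euclidean Laplacian of $\tau$ is therefore $O_*(r^{-2})$. After cutting it off, its Newtonian potential is $O_*(1)$. The difference between $\tau$ and this potential is harmonic on a punctured ball and is $O_*(r^{-1})$. So it is a multiple of $1/r$ plus a smooth function. Dividing by $\rho$ gives $s=\kappa/r+O_*(1)$ for some $\kappa$.

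By \eqref{eqF}, $F=\frac\kappa{10}\mu(p)*_0d(1/r)+F'$, where $F'$ is closed and $O_*(r^{-1})$. Integrating over spheres shrinking to $p$ and comparing with \eqref{eqFlux} gives $\kappa\mu(p)=5v$. The integral $\beta(w)=\int_0^1t\,w\lrcorner F'(tw)\,dt$ converges and is $O_*(1)$. It satisfies $d\beta=F'$, because the pullback of $F'$ by $w\mapsto tw$ tends to zero with $t$.
\end{proof}

\begin{prop}\label{propExtend}
The structure $\varphi$ extends smoothly over an added orbit above $p$, whose stabiliser is the circle generated by $v$.
\end{prop}
\begin{proof}
As $v$ is primitive, $\T$ is the product of its circle and a $3$-torus $T^3$. Let $\theta'$ be the Maurer--Cartan form of $T^3$. Over a punctured ball, a torus bundle with connection is determined by its curvature. So near $p$ we may identify $\mathring M$ with the complement of $\{0\}\times T^3$ in a neighbourhood of it in $\R^4\times T^3$, with
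$$\theta=v\vartheta+\theta'+\beta.$$

We express the coframe of theorem \ref{thmLocal} in terms of \eqref{eqFlat} and $\theta'$. By \eqref{eqAsy} and lemma \ref{lemPole}, $\kappa>0$ and
$$\langle\xi,v\rangle=\tfrac\kappa5+O_*(r),\qquad\langle\xi^a,v\rangle=O_*(r),\qquad H=\frac\kappa{40r}\big(1+O_*(r)\big).$$
Since $\theta^0=\langle\xi,\theta\rangle$ and $\theta^a=\langle\xi^a,\theta\rangle$, it follows that
$$e^0=\sqrt{\kappa/20}\;e^0_0,\qquad e^a=\sqrt{\kappa/20}\;e^a_0,\qquad\theta^a=\langle\xi^a(p),\theta'\rangle,$$
up to errors whose coefficients in the coframe $(e_0^0,e_0^a,\theta')$ are $O_*(r^{1/2})$. The leading terms define a $G_2$ structure $\varphi_0$ with constant coefficients on $\R^4\times T^3$. Recall that $2r=|z|^2$, and note that the forms \eqref{eqFlat} have derivatives of size $O(|z|^{-1})$. So for every $\epsilon>0$,
$$|\varphi-\varphi_0|\leq C_\epsilon|z|^{1-\epsilon},\qquad|\partial\varphi|\leq C_\epsilon|z|^{-\epsilon}.$$
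Thus $\varphi$ extends as a $G_2$ structure of class $W^{1,q}$ for every $q<\infty$, and its metric $g$ has the same regularity.

We finish with the argument of DeTurck and Kazdan \cite{DK}. A metric of this class has harmonic coordinates of class $W^{2,q}$ \cite{Tay}. In these coordinates $g$ and $\varphi$ are still of class $W^{1,q}$, and the added orbit is a $C^1$ submanifold of codimension four. Away from it, $\Ric=6g$ takes the form
$$\partial_i(g^{ij}\partial_jg_{lm})=Q_{lm}(g,\partial g),$$
with $Q$ at most quadratic in $\partial g$. There are cut-off functions for the orbit whose gradients tend to zero in $L^2$, so this equation holds weakly across it. Elliptic regularity shows that $g$ is smooth. The harmonic charts then form a smooth atlas extending that of $\mathring M$. A nearly parallel structure satisfies $\nabla^g_X\varphi=X\lrcorner\psi$. This holds almost everywhere, and bootstraps to the smoothness of $\varphi$. Finally, $\T$ acts continuously by isometries, and hence smoothly.
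\end{proof}

\begin{proof}[Proof of theorem \ref{thmMain}(b)]
Adding these $k$ orbits gives a closed toric nearly parallel $G_2$ manifold $M$. Its multi-moment map is $x/\rho$, so its weights are the $v_i$.

By \eqref{eqCoframe} and the uniform $L^2$ bound on $s$,
$$\Vol(M)=(2\pi)^4\int\tfrac14H\,dA=\tfrac{\pi^4}{10}\lim I(h_n).$$
For $h_n$, the inequality \eqref{eqZon} holds with $m=\frac12I$. The norm $\|\cdot\|$ is the support function of an ellipsoid of volume $\approx|K|^{-1}$. By lemma \ref{lemLp}, the body with support function $Z_{\sigma_n}$ thus has volume $\approx I^4/|K|\approx I^{-1}$, with absolute constants. By \eqref{eqZlim} these bodies converge to the zonotope $20\pi\sum[-v_i,v_i]$. Its volume is $(40\pi)^4\sum|\det(v_i,v_j,v_l,v_m)|$, which gives the estimate.
\end{proof}

\section{Some topology}

\begin{lemma}\label{lemEquiv}
Consider closed $7$-manifolds with a $\T$-action whose orbit space is $\Sp^3$. Suppose that the action is free except on $k$ orbits, which have Hopf slices, circle stabilisers generated by the $v_i$, and Chern classes as in \eqref{eqFlux}. Any two such manifolds with the same $v_i$ are equivariantly diffeomorphic.
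\end{lemma}
\begin{proof}
Tubular neighbourhoods of corresponding orbits are equivariantly diffeomorphic. By \eqref{eqFlux}, these identifications respect the orientations of the orbit spaces. The complements are principal bundles over $\Sp^3$ with $k$ balls removed. By the disc theorem, the identification of the boundary spheres extends to these bases. It lifts to the bundles because their Chern classes agree. On each boundary component the lift differs from the given identification by a map $\Sp^2\to\T$. This map is null-homotopic, so it can be absorbed in a collar.
\end{proof}

Together with section \ref{secGlobal}, this completes the proof of theorem \ref{thmMain}.

To identify the manifolds we use a result of Galaz-Garc\'ia and Reiser \cite[Corollary G]{GGR}. In the spin case in dimension seven it reads as follows. If a closed simply connected spin $7$-manifold $M$ has an effective $T^5$-action in which some circle acts freely, then $M$ is diffeomorphic to $N_b$ with $b=b_2(M)$.

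\begin{lemma}\label{lemT5}
On a closed toric nearly parallel $G_2$ manifold, the action of $\T$ extends to a smooth effective action of $T^5$.
\end{lemma}
\begin{proof}
Let $Z$ be the moment-angle manifold of a $k$-gon \cite{BP}. It carries an action of $T^k$ whose orbit space is the polygon, and the stabiliser over the $i$th edge is the circle generated by the basis vector $E_i$, for $i\in\Z/k$. Let $T'\subset T^k$ be the kernel of the product of the coordinates. Then $Z/T'$ is the product of the polygon and a circle, with the circle collapsed over the boundary. This is $\Sp^3$.

The group $T'$ acts freely except over the vertices. There it has Hopf slices, with stabilisers generated by $E_i-E_{i-1}$. These vectors generate the lattice of $T'$, and their only relation is that their sum is zero. By Stokes' theorem the signs of the Chern classes around the $k$ orbits are therefore all equal.

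Sending $E_i-E_{i-1}$ to $v_i$ defines a surjection $T'\to\T$. Its kernel $\Gamma$ acts freely on $Z$, because the $v_i$ are primitive. By lemma \ref{lemEquiv}, $M\cong Z/\Gamma$, on which $T^k/\Gamma\cong T^5$ acts effectively.
\end{proof}

\begin{proof}[Proof of corollary \ref{corTop}]
Begin with the standard basis of $\Z^4$. If $b$ is even, add $(-1,-1,-1,-1)$. If $b$ is odd, add $(n,-1,0,0)$ and $(-n-1,0,-1,-1)$ for some $n\geq1$. Then add $\lfloor b/2\rfloor$ pairs $\pm(1,m,0,0)$, with distinct values of $m\geq2$. This is a weight system with $k=b+5$ which generates $\Z^4$.

By theorem \ref{thmMain} and proposition \ref{propSphere}, it belongs to a simply connected manifold with $b_2=b$. This manifold is spin, since it has a $G_2$ structure. Each weight together with $(0,1,1,0)$ extends to a basis of $\Z^4$, so the circle generated by $(0,1,1,0)$ acts freely. By lemma \ref{lemT5} and \cite{GGR}, the manifold is $N_b$.

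If $b\geq1$, we can let $n$ or one of the $m$ tend to infinity, and then the volume tends to zero. For the last claim, a simply connected example with $b_2=0$ has five weights, which generate $\Z^4$ and sum to zero. Any four of them form a basis, so this is the system above.
\end{proof}

\section{Polynomial solutions}

This section is independent of the others, and $x,y,z$ now denote coordinates on $\R^3$. The right hand side of \eqref{eqNK} is $\cP\phi$, where $\cP$ multiplies a monomial of degree $n$ by $(n-1)(n-\frac83)$. In place of Hesse's theorem, which is the tool in \cite{Dix}, we use the following.

\begin{theorem}[{de Bondt \cite[Theorem 2.2]{dB}}]
Let $\phi\in\R[x,y,z]$ have $\det\Hess\phi\neq0$. After a linear change of coordinates, there are weights $0<w_1\leq w_2\leq w_3$ for $x,y,z$ such that the part of $\phi$ of highest weight has non-zero Hessian determinant.
\end{theorem}

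\begin{proof}[Proof of theorem \ref{thmPoly}]
By the classification in \cite{Dix}, it suffices to prove that $\deg\phi\leq4$. Discard the linear terms of $\phi$, and choose coordinates and weights as above. If $\phi$ has weight $m$, then the two sides of \eqref{eqNK} have weights $3m-2\sum w_i$ and $m$. So every monomial of $\phi$ has weight at most $w_1+w_2+w_3$. A triangular substitution preserves this property and makes the quadratic part $x^2+y^2+z^2$. Since $z^2$ occurs, $w_3\leq w_1+w_2$. If $w_1=w_2$, this gives $\deg\phi\leq4$. So assume $w_1<w_2$.

We will use two facts, which follow by comparing leading coefficients. Let $a(x)$ be a polynomial of degree $n\geq3$. Then
\begin{enumerate}
\item[(i)] $(4-\frac13x^2)a''-\cP a$ has degree $n$;
\item[(ii)] $(4-\frac13x^2)a''+\frac23xa'-y^{-1}\cP(ay)$ has degree $n$.
\end{enumerate}

\emph{Case $w_2=w_3$.} After rotating $y$ and $z$, the weight bound gives
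$$\phi=(1+\tfrac12q_1x)y^2+(1+\tfrac12q_2x)z^2+b_1(x)y+b_2(x)z+c(x),$$
with $q_i$ constant and $b_i=O(x^2)$. The Hessian determinant is
$$(2+q_1x)(2+q_2x)\phi_{xx}-(2+q_2x)(q_1y+b_1')^2-(2+q_1x)(q_2z+b_2')^2.$$
The coefficient of $y^2$ in \eqref{eqNK} gives $q_1^2=\frac13$ and $q_2=-q_1$. By (ii), the coefficient of $y$ gives $\deg b_1\leq2$, and its value at $x=0$ gives $b_1''(0)=0$. So $b_1=0$, and likewise $b_2=0$. Now (i) gives $\deg c\leq2$, and $\phi$ is cubic.

\emph{Case $w_2<w_3$.} The weight bound gives $\phi=z^2+z\beta+\alpha$, where
$$\beta=\lambda xy+b(x),\qquad\alpha=a_3y^3+a_2(x)y^2+a_1(x)y+a_0(x).$$
Here $\lambda$ and $a_3$ are constants, $\deg a_2\leq2$, $a_2(0)=1$, and $b,a_1=O(x^2)$. Equation \eqref{eqNK} becomes
$$2\det\left(\Hess\alpha+z\Hess\beta-\tfrac12d\beta\otimes d\beta\right)=\cP\phi.$$
The coefficient of $z^2$ gives $\lambda^2=\frac13$. The coefficients of $zy$ and $zy^0$ give
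\begin{equation}\label{eqZ1}
3a_3b''=2\lambda a_2',\qquad\lambda a_1'=a_2b''-\tfrac13(x^2b''-xb').
\end{equation}
Hence $b''(0)=a_2'(0)=0$. Differentiating at $x=0$ then gives $3a_3a_1''(0)=2a_2''$.

The coefficient of the monomial $y^2$ in \eqref{eqNK} is $4(a_2''-\frac16)+12a_3a_1''(0)=-\frac23$. So $a_2''=0$ and $a_2=1$. The coefficient of $y^3$ is $-2a_3=\frac23a_3$, so $a_3=0$. The coefficient of $yz^0$ now reads
$$(4-\tfrac13x^2)a_1''+\tfrac23xa_1'-y^{-1}\cP(a_1y)=4\lambda b'.$$
If $b\neq0$, it has degree $n\geq3$, and \eqref{eqZ1} gives $\deg a_1=n+1$. This contradicts (ii). So $b=0$, and then $a_1=0$. Finally (i) gives $\deg a_0\leq2$, and again $\phi$ is cubic.
\end{proof}

\end{document}
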